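\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\hen}{\mathrm{hen}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Resolution up to Frobenius]{Resolution of singularities up to Frobenius and uniform Frobenius test exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
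Let $X$ be a variety of arbitrary dimension over an algebraically closed field of characteristic $p>0$. We construct a projective birational morphism $W\to X$ from a normal variety with the following properties:
\begin{enumerate}
\item $W$ is perfectly smooth, i.e. \'etale locally it is universally homeomorphic to a smooth variety;
\item A single exponent tests the Frobenius closure and the tight closure of every ideal on $W$, and all local rings of $W$ are $F$-nilpotent.
\end{enumerate}
The first property is resolution of singularities in the category of perfect varieties.
\end{abstract}

\maketitle

\section{Introduction}
Let $I$ be an ideal in a Noetherian ring $R$ of prime characteristic $p$. An element $x$ lies in the {\it Frobenius closure} $I^F$ when $x^{p^e}\in I^{[p^e]}$ for some $e$. The least $e$ that serves for all $x\in I^F$ is the {\it Frobenius test exponent} of $I$. Katzman and Sharp \cite{KS06} asked for a bound independent of $I$, and Brenner \cite{B06} showed that there may be none, even on a normal surface. For parameter ideals, bounds were obtained in Cohen-Macaulay rings \cite{KS06}, in generalized Cohen-Macaulay rings \cite{HKSY06}, and by Quy \cite{Q19} when Frobenius is nilpotent on the lower local cohomology; see also \cite{M19}. The last class contains the $F$-nilpotent rings. Among excellent equidimensional local rings, these are the ones in which the tight closure $\fq^*$ of every parameter ideal equals $\fq^F$ \cite{PQ19}.

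All of these properties hold, and for all ideals, if there is a regular ring between $R$ and $R^{1/p^e}$. In this paper we show that every variety has a birational model on which such a regular ring exists \'etale locally at every point. This is a form of resolution of singularities in characteristic $p$.

Resolution in the usual sense is available in dimension at most three \cite{CP19}. In arbitrary dimension, de Jong \cite{dJ96,dJ97} constructed smooth alterations, and Gabber \cite{IT14} and Temkin \cite{T17} restricted the primes dividing their degree. On the birational side there are Kawasaki's Cohen-Macaulay models \cite{Ka00}, and the quotients of de Jong's Galois alterations, which are birational up to a purely inseparable extension. These quotients can have wild singularities, which need not be $F$-nilpotent. Abramovich and Oort \cite{AO00} asked for a smooth purely inseparable alteration. The closest result to ours is Temkin's inseparable local uniformization \cite{T13}, which gives such an alteration along one valuation at a time. Our main result gives a single projective model.

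\begin{maintheorem}
Let $X$ be a variety over an algebraically closed field $k$ of characteristic $p>0$, and $Z\subsetneq X$ a closed subset. Then there is a projective birational morphism $\pi:W\to X$, with $W$ normal, such that:
\begin{enumerate}
\item Every point of $W$ has an \'etale neighborhood $U$ admitting a finite universal homeomorphism $U'\to U$, where $U'$ is smooth and the reduced preimage of $Z$ in $U'$ is a normal crossings divisor;
\item There is an integer $e$ such that $I^*=I^F$ and $(I^*)^{[p^e]}=I^{[p^e]}$ for every ideal $I$ of every local ring or affine coordinate ring of $W$. All local rings of $W$ are $F$-nilpotent.
\end{enumerate}
\end{maintheorem}

Part (1) says that the perfection of $W$ is perfectly smooth in the sense of Zhu \cite[Appendix A]{Z17}. To our knowledge, even the existence of an $F$-nilpotent model is new in dimension at least four. We do not claim that the covers $U'$ can be glued, so the question of Abramovich and Oort is not settled here. Nor do we claim that $\pi$ is an isomorphism over the smooth locus.

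The proof has two parts. We construct a toroidal Galois alteration on which the stabilizers are constant along the strata (Theorem \ref{alteration}). We then show that its quotient becomes toroidal after a subdivision and passage to the perfection, however wild the action is (Theorem \ref{local}). The induction through stable curves is de Jong's. The plan of dividing by the Galois group, and the use of ideals generated by eigenfunctions, come from the characteristic zero argument of Abramovich and de Jong \cite{AdJ97}. Averaging with an almost integral element of trace one goes back to Tate \cite{Ta67}, and the deep ramification of perfect fields is also essential in \cite{T13}.

Section 2 collects the tools, and Section 3 contains the proof.

\section{Preliminaries}
Throughout, $k$ is algebraically closed of characteristic $p$, and $q$ denotes a power of $p$. Varieties are integral, separated and of finite type over $k$. Points are closed unless the context says otherwise. Groups are finite and act over $k$, not necessarily faithfully. An element is {\it tame} if its order is prime to $p$, and a {\it $p$-element} if its order is a power of $p$.

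\subsection{Frobenius closure on perfectly smooth varieties}
For a domain $R$ put $R_\perf=\bigcup_q R^{1/q}$. Perfection does not change the \'etale site, and it commutes with henselization $R\mapsto R^\hen$ and with taking invariants. Recall that $x\in I^*$ if there is $c\ne0$ with $cx^q\in I^{[q]}$ for all $q\gg0$.

\begin{definition}
Let $W$ be a normal variety and $D$ a closed subset. The pair is {\it perfectly toroidal} at $w$ if $(\cO^\hen_{W,w})_\perf$ is isomorphic to the corresponding ring at a point of a toric variety, with $D$ corresponding to the toric boundary. It is {\it perfectly smooth} at $w$ if the toric variety can be taken smooth.
\end{definition}

Such an isomorphism extends to the perfections of \'etale neighborhoods, so both conditions are open. In the perfectly smooth case we obtain an \'etale neighborhood $\Spec R'$ and a smooth algebra $S$ with $R'_\perf=S_\perf$. Both algebras are finitely generated, so after replacing $S$ by a ring of roots we have
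\begin{equation}\label{sandwich}
R'\subseteq S\subseteq R'^{\,1/q}.
\end{equation}

\begin{lemma}\label{exponent}
If $W$ is perfectly smooth, then it has property {\rm(2)} of the Main Theorem.
\end{lemma}
\begin{proof}
Cover $W$ by finitely many neighborhoods as in \eqref{sandwich}, with a common $q=p^e$. Every local ring $(R,\fm)$ of $W$, at a closed point or not, then has a local essentially \'etale extension $R'$ satisfying \eqref{sandwich} with $S$ regular. If $x\in I^*$, then $x\in(IS)^*=IS$. Hence $x^q\in I^{[q]}R'\cap R=I^{[q]}$. The affine case follows by localizing.

The map $H^i_\fm(R)\to H^i_\fm(R')$ is injective, and $F^e$ on its target factors through $H^i_\fm(S)$. This last module vanishes for $i<\dim R$, and its zero submodule is tightly closed for $i=\dim R$. So $F^e$ kills the lower local cohomology of $R$ and the tight closure of zero in the top one, which means that $R$ is $F$-nilpotent.
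\end{proof}

\subsection{Toroidal varieties}
A {\it toroidal variety} is a normal variety $Y$ with a reduced divisor $D$, its {\it boundary}, such that $(Y,D)$ is \'etale locally a toric variety with its toric boundary. We call $Y\setminus D$ the {\it interior}.

A {\it monomial} at $y$ is an element of the fraction field of $\cO^\hen_{Y,y}$ that is a unit on the interior. In particular, a unit multiple of a monomial is a monomial. Let $M_y$ be the group of monomials modulo units, and $M_y^+$ the monoid of regular ones. The {\it strata} are the connected components of the loci where $M_y$ has a given rank. They are smooth, and locally they are the torus orbits. {\it Coordinates} at $y$ are the pullbacks $x_1,\dots,x_d$ of a basis of characters under an \'etale toric chart; some of them may be units.

A {\it toroidal modification} is a composite of normalized blow-ups of ideals locally generated by monomials. Near $y$ it is given by a subdivision of the cone dual to $M_y^+$. We use the following standard facts \cite{KKMS73,K94,AW97,N06,IT14}.
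\begin{enumerate}
\item[(T1)] The toroidal modifications $Y_\alpha\to Y$ form a countable directed system. Finitely many given monomials become locally totally ordered by divisibility on a fine enough $Y_\alpha$. If $G$ acts on $(Y,D)$, a cofinal family of the $Y_\alpha$ are equivariant and {\it strict}: $Y_\alpha$ is smooth, its boundary has simple normal crossings, and distinct boundary components in one orbit are disjoint.
\item[(T2)] A finite cone complex with an integral structure and a group action has an equivariant projective subdivision into regular cones.
\item[(T3)] A morphism of toroidal varieties which at $y$ is an isomorphism on the monoids $M^+$ and is \'etale on the strata is \'etale at $y$. Hence coordinates may be multiplied by units that equal $1$ on the stratum, or modulo $\fm_y^2$. On a strict variety they can thus be replaced by rational functions.
\end{enumerate}

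A {\it limit point} of $Y$ is a compatible system $y=(y_\alpha)$ of points of the $Y_\alpha$, that is, a $k$-point of Kato's valuative space. Its local ring is $\cO_y=\bigcup_\alpha\cO_{Y_\alpha,y_\alpha}$.

\begin{lemma}\label{compact}
Consider an open property of points of the $Y_\alpha$ which passes from a point to all points above it. If every limit point has the property at some stage, then all points of some $Y_\alpha$ have it. The same holds after pulling the system back to a variety \'etale over $Y$.
\end{lemma}
\begin{proof}
Choose a cofinal sequence. The points without the property form an inverse system of closed sets. The transition maps are proper, so at each stage the images of the later sets are closed, and they stabilize. The stable images map onto one another. If they were nonempty, they would contain a limit point.
\end{proof}

\subsection{Good actions}
\begin{definition}
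Let $G$ act on a toroidal variety $(Y,D)$. An element of the stabilizer $G_y$ is {\it good at $y$} if it acts trivially on $M_y$ and on the stratum through $y$. The action is {\it good} if every element is good at each of its fixed points.
\end{definition}

Suppose that $H$ fixes $y$ and acts trivially on $M_y$. A monomial $m$ of class $\lambda$ defines a character $\chi_\lambda(g)=(gm/m)(y)$ of $H$. These characters have order prime to $p$, so $\chi_\lambda$ is also defined for $\lambda\in M_y[1/p]$.

\begin{lemma}\label{good}
Suppose that all elements of $H$ are good at $y$.
\begin{enumerate}
\item A subgroup $\mu\subseteq H$ of order prime to $p$ admits coordinates that are eigenvectors. Near $y$, the fixed scheme of $h\in\mu$ is defined by the ideal $\fb_h$ generated by the regular monomials with $\chi_\lambda(h)\neq1$. If $H$ acts faithfully, the common kernel of the $\chi_\lambda$ is a $p$-group.
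\item Let $y'$ lie above $y$ on an equivariant toroidal modification. Then $H_{y'}$ contains all $p$-elements of $H$, and all its elements are good at $y'$.
\item A class $\lambda\in M_y[1/p]$ is represented by an $H$-invariant monomial of the perfection if and only if $\chi_\lambda=1$.
\item Let $T$ be a stratum of $\Spec\cO^\hen_{Y,y}$, and $N\subseteq H$ the subgroup acting trivially on $T$. Every character of $H/N$ is the character of a monomial invertible on $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the stratum $S$ through $y$, the map $g\mapsto(gm/m)|_S$ is a homomorphism. Its values are roots of unity, hence are the constants $\chi_\lambda(g)$.

(1) Replace a coordinate $x$ of class $\lambda$ by $|\mu|^{-1}\sum_{g\in\mu}\chi_\lambda(g)^{-1}gx$, using (T3). Then $\mu$ acts on the chart through the torus, and the assertions follow.

(2) The strata above $S$ are locally torus bundles over $S$. Each $g$ acts on them as translation by a constant torsion point, and a torus has no points of order $p$.

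(3) Necessity is clear. Conversely, we may assume $\lambda\in M_y$. Let $m'$ be the norm of a representative under a Sylow $p$-subgroup $Q$. Then $\sum_{g\in H/Q}gm'$ is an invariant unit multiple of $m'$. Take its $|Q|$-th root.

(4) By (1) applied to the closure of $T$, the common kernel in $H/N$ of these characters is a $p$-group. Every character is trivial on it, so duality for finite abelian groups gives the claim.
\end{proof}

\subsection{Henselian monoid rings}
We need two facts on henselian pairs \cite[More on Algebra, Henselian pairs]{SP}.
\begin{enumerate}
\item[(H1)] Whether $(A,I)$ is henselian depends only on the nonunital ring $I$.
\item[(H2)] If $(A,I)$ is henselian, a map from a smooth $k$-algebra to $A/I$ lifts to $A$. Lifts extend uniquely along ind-\'etale maps.
\end{enumerate}
For a ring $C$ and a totally ordered abelian group $\Lambda$, let $C\langle\Lambda\rangle$ be the henselization of $C[\Lambda_{\ge0}]$ along the ideal of positive monomials.

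\begin{lemma}\label{lex}
Let $\Lambda=\Gamma\times\Lambda'$ be ordered lexicographically. Put $C'=C\langle\Lambda'\rangle$, and let $C''$ be obtained from $C'$ by inverting the monomials. Then $C\langle\Lambda\rangle$ is the ring of elements of $C''\langle\Gamma\rangle$ whose constant term lies in $C'$.
\end{lemma}
\begin{proof}
The ring $C'\oplus C''[\Gamma_{>0}]=C'\otimes_{C[\Lambda'_{\ge0}]}C[\Lambda_{\ge0}]$ is ind-\'etale over $C[\Lambda_{\ge0}]$. Let $(R,I)$ be its henselization along the second summand. Since $R/I=C'$ is henselian along its positive monomials, $R=C\langle\Lambda\rangle$. By flatness, the monomials from $\Lambda'_{\ge0}$ act bijectively on $I$. Inverting them therefore leaves $I$ unchanged, and it produces $C''\langle\Gamma\rangle$ by (H1). The claim follows on comparing the quotients by $I$.
\end{proof}

\subsection{Stable curves}
We use the following results \cite{Kn83,dJ96}.
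\begin{enumerate}
\item[(S1)] A stable pointed curve over the function field of a projective variety extends to a stable pointed curve over a projective alteration.
\item[(S2)] The scheme of isomorphisms between two stable pointed curves is finite and unramified over the base.
\item[(S3)] Forgetting markings gives a canonical contraction, whose fibers are points or trees of smooth rational curves.
\end{enumerate}
In a family of pointed nodal curves, nodes and marked points are called {\it special}. An {\it inversion} is an automorphism that fixes a node and exchanges its two branches.

\section{Proof of the main theorem}

\subsection{Invariants of triangular actions}
Let $\nu:\ZZ^d\to\Lambda$ be a surjection onto a totally ordered group. A {\it limit ring} with coordinates $x_1,\dots,x_d$ is a local ring $\cO$ with residue field $k$, essentially \'etale over $k[x^a\mid\nu(a)\ge0]$, in which $x^a$ is a nonunit whenever $\nu(a)>0$. The local ring of a limit point is a limit ring.

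For a convex subgroup $\Lambda'\subseteq\Lambda$, the $x^a$ with $\nu(a)>\Lambda'$ generate a {\it monomial prime} $\fp$. Its {\it stratum} is obtained from $\Spec\cO/\fp$ by inverting the remaining monomials. These monomials act bijectively on $\fp$. In particular, an element congruent modulo $\fp$ to a monomial outside $\fp$ is itself a monomial.

\begin{definition}
An action of $H$ on a limit ring $\cO$ is {\it good} if all $hx_i/x_i$ are units and each $h$ acts on each stratum either trivially or with empty fixed scheme. It is {\it triangular} if, for some coordinates, there are local inclusions of $H$-stable subrings
$$k=\cO_0\subseteq\cO_1\subseteq\dots\subseteq\cO_d=\cO,$$
where $\cO_i$ is a limit ring with coordinates $x_1,\dots,x_i$ on which the action is good. An action of $G$ on a toroidal variety is {\it triangular} if it is good and $G_y$ acts triangularly on $\cO_y$ for every limit point $y$.
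\end{definition}

By Lemma \ref{good}(2), a good action on a variety is good on each $\cO_y$. Triangularity is preserved by equivariant toroidal modifications, by Frobenius twists, and by pulling back along a group homomorphism.

A limit ring with a good action is a union of local rings, at fixed points, of affine $H$-varieties $Y_\sigma$ \'etale over $\Spec k[\sigma^\vee\cap\ZZ^d]$. Here the monoids $\sigma^\vee\cap\ZZ^d$ exhaust $\{\nu\ge0\}$. Indeed, the \'etale algebra, the action and the units $hx_i/x_i$ are all defined at a finite stage. So Lemma \ref{good} applies to $\cO$. We put
$$\Lambda_H=\{\lambda\in\Lambda[1/p]\mid\chi_\lambda=1\}.$$

\begin{theorem}\label{local}
Let $H$ act triangularly on a limit ring $\cO$. Let $C_0$ be the perfection of the henselization of $k[z_1,\dots,z_n]$ at the origin, where $n=d-\operatorname{rank}\Lambda$. Then there is an isomorphism
$$C_0\langle\Lambda_H\rangle\cong(\cO^\hen)^H_\perf$$
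sending each $\lambda$ to a monomial of class $\lambda$.
\end{theorem}
\begin{proof}
We may assume that $H$ acts faithfully, and we use induction on the rank of $\Lambda$. If $\Lambda=0$, there is one stratum and $H$ fixes a point of it, so $H=1$.

Otherwise let $\Lambda'$ be the largest proper convex subgroup, with monomial prime $\fp$. The group $\Gamma=\Lambda/\Lambda'$ is archimedean. The ring $\overline\cO=\cO/\fp$ is a limit ring with value group $\Lambda'$, and $H$ acts on it triangularly. To see this, take a basis of $\nu^{-1}(\Lambda')$ adapted to the flag $\nu^{-1}(\Lambda')\cap\ZZ^i$, and for each rank that occurs take the image of the last $\cO_i$ with that rank. By induction,
\begin{equation}\label{ind}
(\overline\cO{}^\hen)^H_\perf\cong C_0\langle\Lambda'_H\rangle.
\end{equation}
Let $N\subseteq H$ be the kernel of the action on $\overline\cO$, and $P\subseteq N$ the common kernel of the $\chi_\lambda|_N$. By Lemma \ref{good} and its proof, $P$ is a $p$-group, $N/P$ is abelian of order prime to $p$, and
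$$gx_i/x_i\in1+\fp\quad\text{for all }g\in P.$$

{\it Step 1: invariant coordinates.} Let $K_i$ be the fraction field of $\cO_i$, let $P_i$ be the kernel of $P$ on $K_i$, and put $n_i=[P_{i-1}:P_i]$. Then $n_1\cdots n_d=|P|$. The norm
$$y_i=\prod_{g\in P_{i-1}/P_i}gx_i\in x_i^{n_i}(1+\fp)$$
is invariant under $P_{i-1}$. The group $P/P_{i-1}$ acts freely on the ring obtained from $\cO_{i-1}$ by inverting all monomials. So that ring contains an element $\theta_i$ of trace $1$. Its root $\theta_i^{1/q}$ also has trace $1$. Therefore the $P$-invariant element
$$\eta_i=\sum_{g\in P/P_{i-1}}g(\theta_i^{1/q}y_i)$$
satisfies
$$\frac{\eta_i}{y_i}-1=\sum_{g\in P/P_{i-1}}(g\theta_i)^{1/q}\Big(\frac{gy_i}{y_i}-1\Big).$$
The elements $gy_i/y_i-1$ are divisible by a monomial with positive value in $\Gamma$, and the $g\theta_i$ have a common monomial denominator. Since $\Gamma$ is archimedean, we can fix $q$ so large that the right side lies in the radical of $\fp\cO_\perf$ for all $i$.

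Put $q_i=q^{d-i}$. As $K_i$ is separable algebraic over $k(x_1,\dots,x_i)$, we have
$$\widetilde K:=K_1^{1/q_1}\cdots K_d^{1/q_d}=K_d(x_1^{1/q_1},\dots,x_d^{1/q_d}).$$
The first description shows that $\widetilde K$ is $H$-stable and contains $\xi_i=\eta_i^{1/q_i}$. The second shows that the normalization of $\cO$ in $\widetilde K$ is a limit ring with coordinates $x_i^{1/q_i}$. We replace $\cO$ and its coordinates by these. This changes neither the perfection nor the goodness of the action, and triangularity will not be used again. We now have
\begin{equation}\label{xi}
\xi_i\in x_i^{n_i}(1+\fp),\qquad \xi_i\text{ is $P$-invariant},\qquad n_1\cdots n_d=|P|.
\end{equation}
By averaging as in Lemma \ref{good}(1), we may also assume that the $\xi_i$ are eigenvectors for $N/P$.

{\it Step 2: the quotient by $N$.} Let $\cL=\bigoplus n_i\ZZ\subseteq\ZZ^d$. By (T2) we may restrict to stages $Y_\sigma$ for which $k[\sigma^\vee\cap\cL]$ is regular. Inverting the monomials outside $\fp$ gives the open subset $Y_\tau$ belonging to a face $\tau$ of $\sigma$. For fine $\sigma$, its closed stratum $S$ is independent of $\sigma$. After shrinking $Y_\sigma$, the group $N$ acts trivially on $S$, the group $H/N$ acts freely on $S$, and the $\xi_i/x_i^{n_i}$ are units equal to $1$ on $S$. Sending $x_i^{n_i}$ to $\xi_i$ defines a $P$-invariant morphism
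$$\varphi:Y_\tau\to T=\Spec k[\tau^\vee\cap\cL].$$

For $s\in S$, let $A_1\to A_2$ be the map of complete local rings induced by $\varphi$. Filter both rings by an integral weight in the relative interior of $\tau$. By \eqref{xi}, the associated graded map is the same as for the inclusion $k[\tau^\vee\cap\cL]\subseteq k[\tau^\vee\cap\ZZ^d]$. This inclusion is purely inseparable of degree $|P|$. It is flat, because the smaller ring is regular and the larger one is Cohen-Macaulay. Hence $A_2$ is generated by $|P|$ elements as an $A_1$-module. Since $A_1\subseteq A_2^P$, the ring $A_1$ is normal, and $P$ acts faithfully, we get $A_1=A_2^P$.

Thus $Y_\tau/P\to T$ is \'etale along the image of $S$. The group $N/P$ fixes that image and acts on $T$ through the torus. So $Y_\tau/N$ is \'etale over the toric variety $T/N$ along the image $S'$ of $S$. In particular, it is toroidal there, with smooth affine stratum $S'$. Let $\Gamma_N\subseteq\Gamma$ be the group of values of the $N$-invariant products of powers of the $\xi_i$. Choose such products $t_1,\dots,t_r$ whose values form a basis of $\Gamma_N$.

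{\it Step 3: an equivariant product decomposition.} Let $A$ be obtained from $\cO^\hen$ by inverting the monomials outside $\fp$. Put $\fq=\fp A\cap A^N$ and $C=A^N/\fq$. Since $\fp A=\fp\cO^\hen$, the pairs $(A^N,\fq)$ and $(A^H,\fq^H)$ are henselian by (H1). The ring $A^N$ is a filtered colimit of rings \'etale over the various $Y_\tau/N$, and $C$ is ind-\'etale over $S'$. Also $C_\perf=(A/\fp A)_\perf$, as one sees from the coefficients of $\prod_{g\in N}(u-gf)$ for $f\in A$.

The group $Q=H/N$ acts freely on $S'$. So $S'/Q$ is smooth, and $A^N$ contains an element $\theta$ of $Q$-trace $1$. In particular $A^H\to C^H$ is onto. By (H2), the map $\cO(S'/Q)\to C^H$ lifts to $A^H$, and the lift extends uniquely to a section $C\to A^N$. By uniqueness this section is equivariant. We use it to regard $C$ as a subring of $A^N$.

For $h\in Q$ let $c_{jh}\in C^\times$ be the class of $ht_j/t_j$. Replace $t_j$ by
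$$\sum_{h\in Q}h(\theta)\,c_{jh}^{-1}\,h(t_j)\ \in\ t_j(1+\fq).$$
The cocycle relation gives $ht_j=c_{jh}t_j$. The $t_j$ and the map $\cO(S')\to A^N$ are defined at every sufficiently late stage of the colimit. At such a stage they give a morphism to the product of $S'$ and a toric variety with lattice $\Gamma_N$. It is \'etale along the stratum, by Step 2 and (T3). Hence $A^N$ is ind-\'etale over $\cO(S')[(\Gamma_N)_{\ge0}]$. Since it is henselian along $\fq$ with quotient $C$, we conclude that
$$A^N=C\langle\Gamma_N\rangle.$$

By Lemma \ref{good}(4), the value of $t_j$ lifts to some $\lambda_j\in\Lambda_H$. By Lemma \ref{good}(3), there is an $H$-invariant monomial $m_j$ of the perfection with class $\lambda_j$. Let $c_j\in C_\perf^\times$ be the constant term of $m_j/t_j$. Then $c_jt_j$ is a monomial of class $\lambda_j$. It is $H$-invariant, because $h(c_jt_j)/(c_jt_j)$ lies in $C_\perf$ and has constant term $1$. We use the $c_jt_j$ as variables in the perfection of $C\langle\Gamma_N\rangle$. Since $C$ is finite \'etale Galois over $C^H$, taking invariants gives
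\begin{equation}\label{tube}
A^H_\perf=C^H_\perf\langle\Gamma_N[1/p]\rangle.
\end{equation}

{\it Step 4: conclusion.} The ring $\cO^\hen$ consists of the elements of $A$ whose class modulo $\fp A$ lies in $\overline\cO{}^\hen$. Hence $(\cO^\hen)^H_\perf$ consists of the elements of \eqref{tube} whose constant term lies in the ring \eqref{ind}. Inverting the monomials in \eqref{ind} gives $C^H_\perf$. Finally, the $\lambda_j$ identify $\Lambda_H$ with the lexicographic product $\Gamma_N[1/p]\times\Lambda'_H$. Lemma \ref{lex} finishes the proof.
\end{proof}

\subsection{Alterations with triangular action}
Let $\cC\to B$ be a family of pointed nodal curves over a toroidal variety, smooth over the interior. At a node it is \'etale locally given by $uv=m$, with $m$ a monomial on $B$. So $\cC$ is toroidal, with boundary the union of the marked sections and the preimage of the boundary of $B$. Over a stratum $T$ of $B$, the strata of $\cC$ are the components of the nonspecial locus and the components of the special locus. The latter are \'etale over $T$.

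\begin{lemma}\label{nodal}
Let $G$ act on such a family without inversions, and triangularly on $B$. Then $G_x$ acts trivially on $M_x$ for all $x\in\cC$, and its elements are good at $x$ if $x$ is special. If the action on $\cC$ is good, then it is triangular.
\end{lemma}
\begin{proof}
In the absence of inversions, $G_x$ preserves each branch of the boundary at $x$. It acts trivially on the stratum of $B$ below $x$. Hence it acts trivially on the stratum through $x$ whenever this is \'etale over the one below.

A limit point $x$ of $\cC$ maps to a limit point $b$ of $B$. Let $x_1,\dots,x_{d-1}$ be coordinates exhibiting the triangularity of $\cO_b$, and pull $\cC$ back to a stage where they are coordinates. They extend to coordinates on $\cC$: adjoin $u$ at a node, an equation of the section at a marked point, and a unit fiber coordinate elsewhere. By (T3), the new coordinate can be made rational on a strict modification. Now take $\cO_{d-1}=\cO_b$ and $\cO_d=\cO_x$.
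\end{proof}

\begin{theorem}\label{alteration}
Let $X$ be a projective variety with function field $K$, let $Z\subsetneq X$ be closed, and let $K'/K$ be finite. Then there are a finite normal extension $L/K$ containing $K'$ and a projective toroidal model $Y$ of $L$ such that:
\begin{enumerate}
\item $G=\Aut(L/K)$ acts triangularly on $Y$;
\item $Y\to X$ is a morphism, and the preimage of $Z$ lies in the boundary.
\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on $d=\dim X$, the case $d=0$ being trivial. Choose $f_1,\dots,f_l\in K^\times$ that include affine coordinates for a projective embedding of $X$, and a regular function on that affine chart vanishing on $Z$. It suffices to obtain (1) with all $f_j$ invertible on the interior. The map to $X$ is then resolved by blowing up an invariant monomial ideal.

We may assume that $K'/K$ is normal. Choose a subfield $E\subseteq K$ of transcendence degree $d-1$ over $k$. For every large enough finite normal extension $E'/E$, the field $K'E'$ is the function field of a smooth, projective, geometrically connected curve $C$ over $E'$, compatibly with enlarging $E'$.

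Let $\Sigma$ be a finite set of geometric points of $C$ that is stable under conjugation over $K$, has at least three elements, and contains the zeros and poles of the $f_j$. By (S1), after enlarging $E'$ the pair $(C,\Sigma)$ extends to a stable pointed curve $\cC\to B$ over a normal projective $\Aut(E'/E)$-equivariant model of $E'$. By (S2), the group $G=\Aut(K'E'/K)$ acts on $\cC\to B$. We call this a {\it stable model}. Such models can be pulled back to larger bases. An element of the larger group that fixes a base point acts on the fiber as its image in the smaller group does.

Suppose that $f$ is regular on an open subset of $\cC$, and that its zero scheme is quasi-finite over $B$. To {\it mark $f$} means to add to $\Sigma$ the zeros of $f$ on the generic fiber and their conjugates, and to pass to a new stable model. By (S3), the new model contracts equivariantly to the pullback of $\cC$. The zero scheme of $f$ is flat over the base, so after pullback it is the closure of its generic fiber. Hence every zero of $f$ lies on the image of a marked section along which $f$ vanishes.

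{\it Step 1: removing inversions.} Start with a stable model $\cC_1$. At a node $uv=m$, the ideal $(u,v)$ defines the singular subscheme of the family. Near each node choose a regular function of the form $\alpha u+\beta v$, with $\alpha,\beta$ units. Finitely many such functions serve for all nodes. Marking them gives a stable model $\cC_2$.

Suppose that $g$ inverts a node of $\cC_2$ over a point $b$. An automorphism of a rooted tree inverts no edge. So this node lies above a node $x$ of $\cC_1$, on the chain of rational curves joining the two branches at $x$. Moreover $g$ reverses the chain, and the node is the middle one. Let $m_1,\dots,m_c\in\cO^\hen_{B,b}$ be the parameters of the successive nodes of the chain, so that $c$ is odd.

There is a marked section through $x$ on which $u$ and $v$ differ by a unit. It leaves the chain between two nodes, say the $j$-th and the next. For a discrete valuation $\omega$ centered at $b$, the orders of $u$ and $v$ on the section are the sums of the $\omega(m_i)$ on the two sides. Therefore
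$$\sum_{i\le j}\omega(m_i)=\sum_{i>j}\omega(m_i).$$
Summing over the $g$-conjugates of $\omega$, we may assume that $\omega(m_i)=\omega(m_{c+1-i})>0$. Then $c=2j$, a contradiction. So $\cC_2$ has no inversions. By the remark on rooted trees, neither does any stable model with more markings.

{\it Step 2: wild fixed points.} Let $x$ be a smooth point of a fiber of $\cC_2$ that is an isolated fixed point of some $g$ in that fiber. Near $x$, the ideal of the fixed scheme $\cC_2^g$ contains a function whose zero scheme is quasi-finite over the base. Finitely many such functions serve for all $x$ and $g$. Marking them gives a stable model $\cC_3\to B_3$.

Suppose that $g$ fixes a nonspecial point $x$ on a fiber component $C'$ of $\cC_3$, and acts nontrivially on $C'$. Then $C'$ is contracted in $\cC_2$, since otherwise $x$ would have become special. So $C'\cong\mathbb P^1$. As $\cC_2$ has no inversions, $g$ also fixes the node of $C'$ leading to a chosen branch of the old fiber. An automorphism of $\mathbb P^1$ of finite order with two fixed points is tame. Thus $g$ is not a $p$-element, and the fiber is singular.

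Apply the induction hypothesis to the quotient of $B_3$ by its group and to the extension $k(B_3)$. We obtain a toroidal base $B\to B_3$ with triangular action, which we may take strict. We choose its boundary to contain the preimage of the discriminant locus and of the vertical parts of the divisors of the $f_j$. Let $\cC\to B$ be the pullback of $\cC_3$, with group $G$.

Over a stratum of $B$, the normalized fiber components with their special points form, \'etale locally, families of smooth stable pointed curves. By (S2), an element that is trivial on one fiber component is trivial on the corresponding stratum of $\cC$. We conclude:
\begin{itemize}
\item[$(*)$] $G$ acts without inversions, it acts freely on the interior of $\cC$, and every $p$-element is good at each of its fixed points.
\end{itemize}

{\it Step 3: tame fixed points.} At a nonspecial point $x$, let $\chi$ be the character of $G_x$ on the cotangent line of the fiber. For tame $h$, let $\Phi_h$ be the part of the fixed scheme $\cC^h$ consisting of nonspecial points with $\chi(h)\ne1$. It is open in $\cC^h$. It is also closed, because $\chi(h)$ is locally constant and $\cC^h$ is a union of strata near each special point, by Lemmas \ref{nodal} and \ref{good}(1). The action is good outside the closed set $\Phi=\bigcup_h\Phi_h$.

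Fix $x\in\Phi$, with image $b$, and put $H=G_x$. Let $P$ be the common kernel of the $\chi_\lambda$ for $\lambda\in M_b$. A tame element of $P$ acts trivially on $B$ and fixes a local section through $x$, so it is trivial by $(*)$. Thus $P$ is the normal Sylow $p$-subgroup of $H$, and the $\chi_\lambda$ are all the characters of the abelian group $H/P$. By the theorems of Schur-Zassenhaus and Hall, $H=P\rtimes\mu$, and every tame element lies in $a\mu a^{-1}$ for some $a\in P$.

Choose a fiber coordinate $z$ vanishing at $x$ that is a $\mu$-eigenvector, and put $z_a=a(z)$ for $a\in P$. Then $H$ permutes the ideals $(z_a)$, and $P$ does so transitively. Let $\fa\ne0$ be the ideal generated by the regular monomials of $B$ with character $\chi$. Let $\fb_h$ be the ideal on $B$ from Lemma \ref{good}(1); it depends only on the image of $h$ in $H/P$.

Take an $H$-stable neighborhood of $x$ in which all stabilizers lie in $H$ and $V=\{z=0\}$ is \'etale over $B$. Shrink it so that the fixed scheme of each $h\in a\mu a^{-1}$ is defined by $(z_a,\fb_h)$ if $\chi(h)\ne1$, and by $\fb_h$ otherwise. On a stratum, $\fa$ is the unit ideal exactly when $\chi$ is the character of an invertible monomial. By duality of characters,
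\begin{equation}\label{support}
\sqrt{\fa}=\bigcap_{h\in\mu,\ \chi(h)\ne1}\sqrt{\fb_h}.
\end{equation}

These data restrict to the corresponding data at every $x'\in\Phi$ in the neighborhood. Indeed, after translating by $P$ we may assume that $x'\in V$. Both $\mu_{x'}$ and $G_{x'}$ map onto the subgroup of $H/P$ killed by the characters of the monomials invertible at $x'$. So $\mu_{x'}$ is a complement in $G_{x'}$, the function $z$ is an eigenvector for it, and $\fa$ localizes to the ideal defined at $x'$. In particular, $\fa$ is a well-defined $G$-stable ideal along $\Phi$.

We claim that on a stratum $T$ of $V$ where $\fa$ vanishes, each $z_a$ vanishes either identically or nowhere. By \eqref{support}, some $h\in\mu$ with $\chi(h)\ne1$ fixes $T$ pointwise. If $z_a$ vanishes at $x'\in T$, then $h'=aha^{-1}$ fixes $x'$. So does the $p$-element $h^{-1}h'$, which by $(*)$ is trivial on the stratum of $\cC$ containing $T$. Hence $h'$ fixes $T$ pointwise, and $z_a$ vanishes on $T$. This proves the claim.

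{\it Step 4: preparing the base.} At a limit point of $V$, the ideal $\fa$ is generated by one of its monomial generators $m$. If $m$ is not a unit, then $\fp=\sqrt{(m)}$ is a monomial prime, and its stratum maps into a stratum $T$ as in the claim. So $z_a|_V$ is zero or a monomial modulo $\fp$. Hence it lies in $\fp$ or is a monomial. By \eqref{support}, some $\fb_h$ with $\chi(h)\neq1$ lies in $\fp$.

Cover $\Phi$ by finitely many neighborhoods as in Step 3, and apply Lemma \ref{compact}. After an equivariant toroidal modification of $B$, there is an integer $n$ such that the following hold locally: $\fa=(m)$; each $z_a|_V$ is a monomial or has its $n$-th power in $(m)$; and $\fb_h^n\subseteq(m)$ for some $h$ with $\chi(h)\ne1$. Here and below, the ideals of Step 3 are replaced by their pullbacks.

Choose $q\ge2n$ congruent to $1$ modulo the prime-to-$p$ part of $|G|$. Replace $B$ by its normalization in $k(B)^{1/q}$, and pull $\cC$ back. The group $G$ is unchanged. Put $r=m^{1/q}$, which again has character $\chi$.

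Consider a point above $x\in\Phi$, with image $b'$ in the new base. The group $P$ fixes $b'$ by Lemma \ref{good}(2). In the henselian local ring write $(z_a)=(z-s_a)$, with $s_a$ from the base. Using normality and translating by $P$, we obtain:
\begin{itemize}
\item[$(**)$] Each $s_a-s_{a'}$ is a monomial or lies in $(r^2)$, and $\fb_h\subseteq(r)$ for some $h\in\mu$ with $\chi(h)\ne1$.
\end{itemize}
After one more toroidal modification, the monomials $r$, the generators of the $\fb_h$, and the monomials among the $s_a-s_{a'}$ are locally totally ordered by divisibility.

{\it Step 5: the blow-up.} For tame $h\in G$, let $J_h$ be the sum of $(r)$ and the pullback of the ideal of $\Phi_h$. It is understood to be the unit ideal away from the preimage of $\Phi_h$. Let $Y\to\cC$ be the blow-up of the product of all the ideals $J_h+J_{h'}$, including those with $h=h'$. It is projective and $G$-equivariant.

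By $(**)$, at a point above $x$ each nonunit ideal in this collection has the form $(z-s_a,\rho)$, where $\rho$ is a monomial dividing $r$. All the ideals $(z-s_a,r)$ occur. The collection is closed under sums, because the monomials involved are totally ordered.

Blow up these ideals one at a time, beginning with the largest. Blowing up $(z-s_a,\rho)$ gives a nodal family with a new component $\mathbb P^1$, which has coordinate $z'=(z-s_a)/\rho$ and is attached at $z'=\infty$. After removing the exceptional factor, the smaller ideals have the same form in $z'$. It follows that $Y\to B$ is a nodal family, smooth over the interior, and that the fiber above our point is a rooted tree with one component for each ideal. In particular there are no inversions.

By Lemma \ref{nodal}, it remains to show that an element $g$ fixing a nonspecial point $y$ is good there. This is clear if $y$ does not lie above $\Phi$. So let $y$ lie on the component $C'$ belonging to $J=(z_a,\rho)$. The element $g$ is trivial on the stratum $T$ of $B$ through $b'$. Locally over $T$, it acts on the stratum through $y$ by $z'\mapsto cz'+e$, where $c$ and $e$ are functions on $T$. Since $g$ has finite order, $c$ is a constant root of unity. We must show that $c=1$ and $e=0$.

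Suppose first that $(\rho)=(r)$. Then $c=1$, because $z_a$ and $r$ both have character $\chi$. Write $(gz_a)=(z_{a'})$. Then $e$ is a unit multiple of the restriction of $(s_a-s_{a'})/r$. It vanishes at $b'$, since $g$ fixes $y$. By $(**)$, the quotient $(s_a-s_{a'})/r$ is a monomial or a multiple of $r$, so it vanishes along $T$.

Suppose now that $\rho$ properly divides $r$. The special points of $C'\setminus\{\infty\}$ are the points where $C'$ meets the sections $z_{a'}=0$ with $z_{a'}\in J$. For such $a'$ we have $J=(z_{a'},\rho)$, so $a'a^{-1}$ preserves $J$. Hence the stabilizer of $C'$ in $P$ acts transitively on these points, and their number is a power of $p$. If $c\ne1$, then $y$ is the only fixed point of $g$ on $C'\setminus\{\infty\}$, and every other orbit has size equal to the order of $c$. That order would then divide a power of $p$, which is impossible. So $c=1$, and $g$ is trivial on $C'$. In particular $g$ fixes a node on $C'\setminus\{\infty\}$. By Lemma \ref{nodal} it fixes the stratum through that node, which is \'etale over $T$. Therefore $e=0$.

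Thus the action on $Y$ is good, hence triangular. The $f_j$ are invertible on the interior, and the induction is complete.
\end{proof}

\subsection{Passing to the quotient}
We now combine the two theorems.

\begin{proof}[Proof of the Main Theorem]
By Chow's lemma, taking a projective closure and blowing up, we may assume that $X$ is projective and that $Z$ is the support of an effective Cartier divisor. Let $Y$ and $G$ be given by Theorem \ref{alteration} with $K'=K$. We give each quotient $Y_\alpha/G$ the image of the boundary. At the image of $y_\alpha\in Y_\alpha$, the perfection of its henselian local ring is
$$R_\alpha=(\cO^\hen_{Y_\alpha,y_\alpha})^{G_{y_\alpha}}_\perf.$$
By Lemma \ref{good}(3), its monomials modulo units form the group $M^0_{y_\alpha}[1/p]$, where $M^0_{y_\alpha}=\{\lambda\in M_{y_\alpha}\mid\chi_\lambda=1\}$.

Every monomial has a power that is invariant up to a unit. So for a finer modification $Y_\beta$, the perfection of $Y_\beta/G$ is covered over $R_\alpha$ by the normalizations of the rings
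\begin{equation}\label{chart}
R_\alpha[\text{invariant monomials with class in }\sigma^\vee],
\end{equation}
where $\sigma$ runs over the cones of the subdivision. If $Y_\alpha/G$ is perfectly toroidal at the image of $y_\alpha$, these rings are pulled back from the same subdivision of the toric model. Hence being perfectly toroidal passes to all points above.

Let $y=(y_\alpha)$ be a limit point, with stabilizer $H$ and value group $\Lambda$. For fine $\alpha$ we have $G_{y_\alpha}=H$ and $M_{y_\alpha}=\Lambda$. Theorem \ref{local} gives
$$\bigcup_\alpha R_\alpha=C_0\langle\Lambda_H\rangle=\bigcup_\alpha R'_\alpha,$$
where $R'_\alpha$ is the henselization at the origin of $C_0[\Lambda_H\cap M^+_{y_\alpha}[1/p]]$. Each of the rings $R_\alpha$ and $R'_\alpha$ is obtained from a finitely generated algebra by localization, henselization and perfection. So we can choose $\alpha$ such that $R_\alpha$ contains $C_0$ and the chosen monomials are already monomials of $R_\alpha$. Then $R'_\beta\subseteq R_\beta$ for all $\beta\ge\alpha$. For the same reason, $R_\alpha\subseteq R'_\beta$ for some $\beta\geq\alpha$. Since $R'_\beta$ is normal, perfect and henselian, \eqref{chart} now gives $R_\beta\subseteq R'_\beta$. Thus $R_\beta=R'_\beta$, and $Y_\beta/G$ is perfectly toroidal at the image of $y_\beta$.

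By Lemma \ref{compact} we may therefore assume that $Y$ is strict and that $Y/G$ is perfectly toroidal everywhere. The lattices $M^0_y$ are constant along the strata. By Lemma \ref{good}(4), restriction to a face maps $M_y^0$ onto the lattice attached to that face. So these lattices form a $G$-invariant integral structure on the cone complex of $Y$. Apply (T2) to this structure, and replace $Y$ by the resulting modification. The toric models of $Y/G$ are now smooth. Hence $Y/G$ is perfectly smooth, and the preimage of $Z$ is a union of boundary components.

The function field of $Y/G$ is a finite purely inseparable extension of $K$. Let $W$ have the same underlying space as $Y/G$, with structure sheaf $\cO_{Y/G}\cap K$. It is the normalization in $K$ of a Frobenius twist of $Y/G$, so it is a normal projective variety. The morphism $Y/G\to X$ factors through a birational morphism $W\to X$, and $W$ has the same perfection as $Y/G$. Now \eqref{sandwich} gives (1), and Lemma \ref{exponent} gives (2).
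\end{proof}

\end{document}
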